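\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bA}{{\bf A}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bF}{{\bf F}}
\newcommand{\oF}{\overline{\bf F}}
\newcommand{\bj}{{\bf j}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
\newcommand{\D}{{\cal D}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cN}{{\cal N}}
\newcommand{\e}{\varepsilon}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

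\title{A Lieb-Thirring inequality for the three dimensional Pauli operator
that is linear in the magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Pauli operator on $\bR^3$ with magnetic field $\bB$ and potential $V$. For every $1\le p\le\infty$ we bound the sum of its negative eigenvalues by a universal multiple of
$$
\int V_-^{5/2}+\int|\bB|V_-^{3/2}+\|\nabla\bB\|_p\|V_-\|_{p'} .
$$
We also show that the Dirac operator has at most $c\int|\nabla\bB|$ zero modes. Both results follow from a local estimate that is valid for every $\bB\in L^{3/2}_{loc}$. The same estimate gives the uniform Lieb-Thirring inequality of Erd\H os and Solovej with no derivatives of $\bB$ in place of four. The proof has two main ingredients:

(i) a flux inequality, which says that low energy states travel along a strong field in one direction only;

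(ii) a counting argument, which bounds the number of states that escape this inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Notations}

Throughout, $\bA\in L^3_{loc}(\bR^3;\bR^3)$ is a vector potential whose magnetic field $\bB=\nabla\times\bA$ belongs to $L^{3/2}_{loc}$, and $V\in L^1_{loc}(\bR^3)$ is real. We write $[x]_\pm=\max\{\pm x,0\}$ and $V_-=[V]_-$. With the Pauli matrices $\bsigma$, the Dirac and Pauli operators on $L^2(\bR^3;\bC^2)$ are
$$
\D=\bsigma\cdot\Pi,\qquad H=\D^2+V,\qquad\text{where}\quad \Pi=-i\nabla+\bA .
$$
We shall often use the Lichnerowicz formula $\D^2=\Pi^2+\bsigma\cdot\bB$.

The operator $\D$ is essentially self-adjoint on $C_0^\infty$. For compactly supported $\bA$ this follows from the Sobolev inequality and the Kato-Rellich theorem. The general case follows by multiplying a spinor in the domain of the adjoint by slowly varying cutoffs. We set
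\begin{equation}\label{eq:var}
\Tr H_-:=\sup\sum_j\Big(-\|\D u_j\|^2-\int V|u_j|^2\Big),
\end{equation}
with the supremum over finite orthonormal families in $C_0^\infty$. If it is finite, then by the min-max principle it equals $\sum_j|e_j|$, where $e_j$ are the negative eigenvalues of the Friedrichs extension of $H$.

\subsection{Summary of previous results}

For a constant field, Lieb, Solovej and Yngvason \cite{LSY} proved
\begin{equation}\label{eq:LSY}
\Tr H_-\le c\int V_-^{5/2}+c\int|\bB|V_-^{3/2}.
\end{equation}
The linear growth in $|\bB|$ agrees with semiclassics. For general fields (\ref{eq:LSY}) is false, because $\D$ may have a kernel \cite{LY}, and a term linear in $V_-$ has to be added.

In the bounds of \cite{E95,LLS,Sob,BFFGS,Sh} for general fields, the new term grows like $b^{3/2}$ when $\bB$ is replaced by $b\bB$. For instance, Lieb, Loss and Solovej \cite{LLS} proved
\begin{equation}\label{eq:LLS}
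\Tr H_-\le c\int V_-^{5/2}+c\|\bB\|_2^{3/2}\|V_-\|_4 .
\end{equation}
Bugliaro, Fefferman and Graf \cite{BFG} lowered the exponent to $17/12$ for $\bB\in H^1_{loc}$. Erd\H os and Solovej \cite{ES99} obtained $5/4$ for more regular $\bB$ and $V$. They reached the optimal exponent $1$ in \cite{ES04a}: if $\bB\in C^4$, then
\begin{equation}\label{eq:ES}
\Tr H_-\le c\int V_-^{5/2}+c\int|\bB|V_-^{3/2}+c\int(|\bB|+L_c^{-2})L_c^{-1}V_- .
\end{equation}
The lengthscale $L_c(x)$ is defined through supremum norms of four derivatives of $\bB$ near $x$; see Section \ref{sec:scales}. Their second paper \cite{ES04b} proves a similar bound for nowhere vanishing fields. It requires one derivative of $\bB$ locally and five derivatives of $\bn=\bB/|\bB|$ globally. A survey is given in \cite{E05}. Later work has treated fractional \cite{BF} and two dimensional \cite{FK} Pauli operators, but to our knowledge \cite{ES04a,ES04b} have remained the best three dimensional results for strong fields of variable direction.

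We prove an inequality (Theorem \ref{thm:main}) that

\begin{itemize}
\item needs no regularity of $\bB$, and implies (\ref{eq:ES}) with a lengthscale that measures only the oscillation of $\bB$;
\item gives the third term $\|\nabla\bB\|_p\|V_-\|_{p'}$, which is exactly linear in $\bB$, in the whole range $1\le p\le\infty$;
\item contains (\ref{eq:LSY}), (\ref{eq:LLS}) and the inequality of \cite{ES04b}, up to the values of the constants.
\end{itemize}

\subsection{Density of zero modes}

Let $n(x)=\sum_j|u_j(x)|^2$ for an orthonormal basis $\{u_j\}$ of $\Ker\D$. The Cwikel-Lieb-Rozenblum inequality gives $\dim\Ker\D\le c\int|\bB|^{3/2}$, and the size of $\|\bB\|_{3/2}$ needed for one zero mode is studied in \cite{FL}. In the examples of \cite{ES01} the dimension grows linearly in the field strength. For $C^4$ fields, \cite{ES04a} gives $n\le c(|\bB|+L_c^{-2})L_c^{-1}$. Related estimates on contact three-manifolds are found in \cite{Ts}.

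We shall prove $\|n\|_p\le c\|\nabla\bB\|_p$ for $1\le p\le\infty$. The case $p=1$ is the scale invariant bound
$$
\dim\Ker\D\le c\int_{\bR^3}|\nabla\bB| .
$$
It is a three dimensional counterpart of the Aharonov-Casher bound by $\frac1{2\pi}\int_{\bR^2}|B|$.

\subsection{Organization of the proof}

The results are stated in Sections \ref{sec:scales} and \ref{sec:main}. Section \ref{sec:proof} reduces them to a bound on the density of states of $\D$ in $[-\lambda,\lambda]$ for smooth fields. The step from such a bound to the eigenvalue sum is Rumin's argument \cite{Ru}.

In Section \ref{sec:geo} we select finitely many points, away from which the field is locally close to a constant. The selection is in the spirit of Rozenblum's coverings \cite{Ro}. We organize the points by nested nets, an idea familiar from computational geometry (compare \cite{CK}).

Section \ref{sec:strong} treats strong fields. There the spin of a low energy state is antiparallel to $\bB$. The spin is also the velocity of $\D$, so current conservation bounds the mass of the state in any slab transversal to the field. This is the chirality of the lowest Landau level \cite{NN}, used as a positive commutator in the manner of the theory of Hall edge states \cite{FGW}. It does not require following the field lines, which is what costs derivatives in \cite{ES04a}. Section \ref{sec:weak} treats weak fields by a magnetic version of a Hardy-Dirac inequality \cite{DELV}.

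Both sections leave errors where the field changes. Section \ref{sec:count} shows that few states feel these errors, by a variant of the dimension bounds of Grothendieck \cite{Gr} and Li \cite{Li}. Section \ref{sec:ex} contains examples, and two technical lemmas are proved in the Appendix.

\medskip
{\it Conventions.} The letter $c$ denotes positive universal constants. From Section \ref{sec:geo} on we use a small universal number $\e>0$; constants $C$ may depend on $\e$, while constants $c$ do not. We write $f\asymp h$ for $c^{-1}h\le f\le ch$. The open ball with center $x$ and radius $r$ is $D(x,r)$, the $L^2$ norm is $\|\cdot\|$, and $p'$ is the exponent dual to $p$.

\section{Measures of variation of the magnetic field}\label{sec:scales}

We compare $\bB$ with an auxiliary vector field, which need not be divergence free.

\begin{definition}[Defect]
Let $\Omega\subset\bR^3$ be open and $\bF\in W^{1,1}_{loc}(\Omega;\bR^3)$. The {\bf defect} of $\bF$ is the function
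\begin{equation}\label{eq:g}
g=|\nabla\bF|+U^{3/2},\qquad U=\Big[|\bB-\bF|-\tfrac14|\bF|\Big]_+ ,
\end{equation}
on $\Omega$, extended by zero to $\bR^3$.
\end{definition}

Thus $g=|\nabla\bB|$ for $\bF=\bB$, and $g=|\bB|^{3/2}$ for $\bF=0$. Oscillations of $\bB$ around $\bF$ of relative size $1/4$ do not contribute to $g$.

\begin{definition}[Oscillation lengthscale]
A radius $r>0$ is {\bf admissible} at $x$ if there is a constant vector $\bB_0$ with $|\bB-\bB_0|\le\frac14|\bB_0|+r^{-2}$ a.e.\ in $D(x,r)$. We let $L(x)$ be the supremum of the admissible radii, and $L(x)=0$ if there are none.
\end{definition}

If $r$ is admissible at $x$, then every positive $r'\le r-|x-y|$ is admissible at $y$. Hence $L$ is $1$-Lipschitz or identically infinite.

The lengthscale in (\ref{eq:ES}) is $L_c=\max\{L_m,L_v\}$. Here $L_m(x)$ is the supremum of the $r$ with $|\bB|\le r^{-2}$ on $D(x,r)$, and $L_v(x)$ is the supremum of the $r$ with
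$$
r^k\sup_{D(x,r)}|\nabla^k\bB|\le\inf_{D(x,r)}|\bB|,\qquad k=1,2,3,4 .
$$

\begin{lemma}\label{lem:L}
(i) If $\bB\in C^4$, then $L\ge L_c/4$.

(ii) Let $0<\alpha\le1$, $m>0$, $0<R\le\infty$, and suppose $|\bB(y)-\bB(x)|\le m|y-x|^\alpha$ for $y\in D(x,R)$. Then at $x$
\begin{equation}\label{eq:holder}
(|\bB|+L^{-2})L^{-1}\le5m^{3/(2+\alpha)}+(|\bB|+R^{-2})R^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Every $r<L_m(x)$ is admissible with $\bB_0=0$. If $r<L_v(x)$, then $r/4$ is admissible with $\bB_0=\bB(x)$.

(ii) Let $r=\max\{m^{-1/(2+\alpha)},(|\bB(x)|/4m)^{1/\alpha}\}$. Then $\min\{r,R\}$ is admissible with $\bB_0=\bB(x)$, and $(|\bB(x)|+r^{-2})r^{-1}\le5mr^{\alpha-1}\le5m^{3/(2+\alpha)}$.
\end{proof}

\section{Main Theorem}\label{sec:main}

Let $f^*$ denote the decreasing rearrangement of $f\ge0$, a function on $(0,\infty)$. For an open set $\Omega$ let $\delta(x)=\dist(x,\bR^3\setminus\Omega)$, with $\delta=\infty$ if $\Omega=\bR^3$.

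\begin{theorem}[Lieb-Thirring inequality]\label{thm:main}
Let $\bB\in L^{3/2}_{loc}$, and let $g$ be the defect of any $\bF\in W^{1,1}_{loc}(\bR^3;\bR^3)$. Then
\begin{equation}\label{eq:main}
\Tr H_-\le c\int V_-^{5/2}+c\int|\bB|V_-^{3/2}+c\int_0^\infty g^*\,(V_-)^* .
\end{equation}
The last integral is at most $\|g\|_p\|V_-\|_{p'}$ for every $1\le p\le\infty$.

If $V_-$ vanishes outside an open set $\Omega$, one may instead use any $\bF\in W^{1,1}_{loc}(\Omega;\bR^3)$, provided that $c\int_\Omega(|\bB|+\delta^{-2})\delta^{-1}V_-$ is added to the right side. The bound then depends only on the field in $\Omega$.
\end{theorem}

Let $P_\lambda$ be the spectral projection of $\D$ for $[-\lambda,\lambda]$ and $\cH_\lambda$ its range. Set $\rho_\lambda=\sum_j|u_j|^2$ for an orthonormal basis of $\cH_\lambda$, so that $\rho_0=n$. Theorem \ref{thm:main} will follow from the next result.

\begin{theorem}[Density of states]\label{thm:dos}
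Let $g$ be the defect of $\bF\in W^{1,1}_{loc}(\Omega;\bR^3)$. Let $\lambda,t\ge0$ and $\Lambda(x)=\lambda+\delta(x)^{-1}$. Then
\begin{equation}\label{eq:dos}
\int_\Omega\Big[\rho_\lambda-c\big(\Lambda^3+\Lambda|\bB|+t\big)\Big]_+\le c\int_\Omega[g-t]_+ .
\end{equation}
\end{theorem}

\begin{corollary}[Linear bounds]\label{cor:lin}
Let $\bB\in W^{1,1}_{loc}$ and $1\le p\le\infty$. Then
\begin{equation}\label{eq:lin}
\Tr H_-\le c\int V_-^{5/2}+c\int|\bB|V_-^{3/2}+c\|\nabla\bB\|_p\|V_-\|_{p'}
\end{equation}
and $\|n\|_p\le c\|\nabla\bB\|_p$, with $c$ independent of $p$. In particular $\dim\Ker\D\le c\int|\nabla\bB|$.
\end{corollary}

\begin{corollary}[Bounds without derivatives]\label{cor:L}
For every $\bB\in L^{3/2}_{loc}$ we have $n\le c(|\bB|+L^{-2})L^{-1}$ a.e., and
\begin{equation}\label{eq:LTL}
\Tr H_-\le c\int V_-^{5/2}+c\int|\bB|V_-^{3/2}+c\int(|\bB|+L^{-2})L^{-1}V_- .
\end{equation}
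\end{corollary}

{\it Remarks.} (i) By Lemma \ref{lem:L}(i), (\ref{eq:LTL}) implies (\ref{eq:ES}). By (\ref{eq:holder}) with $\alpha=1$ it also implies the inequality of \cite{ES04b}, without any assumption on $\bn$.

(ii) Suppose that $V_-\in L^{5/2}$ has compact support, and that $\bB$ is continuous and has no zeros on this support. There the lengthscale $L$ of $b\bB$ is bounded below uniformly in $b$. So continuity suffices for $\Tr H_-=O(b)$ as $b\to\infty$.

(iii) A constant $\bF=\bB_0$ and $p=4/3$ give a common extension of (\ref{eq:LSY}) and (\ref{eq:LLS}):
$$
\Tr H_-\le c\int V_-^{5/2}+c|\bB_0|\int V_-^{3/2}+c\|\bB-\bB_0\|_2^{3/2}\|V_-\|_4 .
$$
Here we used $|\bB-\bB_0|V_-^{3/2}\le V_-^{5/2}+|\bB-\bB_0|^{3/2}V_-$.

(iv) For $p=1$, Corollary \ref{cor:lin} remains true if $\nabla\bB$ is a finite measure. Indeed, $\bB$ then differs from a constant by an $L^{3/2}$ field, and we may take for $\bF$ finer and finer mollifications of $\bB$.

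(v) For fields of constant direction there are bounds with no term linear in $V_-$ \cite{E95,Sob}. Our theorem does not contain these.

\medskip
The last result shows that (\ref{eq:lin}) cannot be improved in three natural directions.

\begin{proposition}[Optimality]\label{prop:opt}
(i) There is a sequence of pairs $(\bB,V)$ for which $\Tr H_-\ge c^{-1}\|\nabla\bB\|_p\|V_-\|_{p'}$ for all $p$, while the first two terms in (\ref{eq:lin}) are $o(\Tr H_-)$.

(ii) For $0<\alpha<1$ there are a compactly supported field $\bB\in C^\alpha$ and a bounded, compactly supported $V$ such that the operators $H(b)$ with field $b\bB$ satisfy
$$
\limsup_{b\to\infty}b^{-\gamma}\Tr H(b)_-=\infty\qquad\text{for every }\gamma<\frac3{2+\alpha}.
$$

(iii) There is no constant $c$ such that $\Tr H_-\le c\int V_-^{5/2}+c\|\bB\|_\infty\int V_-^{3/2}$ for all $V$ and all smooth bounded fields with $\nabla\bn=0$ on $\{\bB\neq0\}$.
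\end{proposition}

By (ii), no H\"older condition of order less than one gives linear growth for fields with zeros, and the exponent in (\ref{eq:holder}) is sharp. By (iii), $\nabla\bB$ cannot be replaced by $|\bB|\nabla\bn$ in (\ref{eq:lin}).

\section{Proof of the Main Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Reduction to smooth fields}

The following special case of Theorem \ref{thm:dos} is proved in Sections \ref{sec:geo}--\ref{sec:count}.

\begin{proposition}\label{prop:smooth}
The bound (\ref{eq:dos}) holds if $\bA,\bF\in C^\infty(\bR^3;\bR^3)$, $\Omega$ is bounded and $\lambda>0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:dos}]
By inner regularity, (\ref{eq:dos}) is equivalent to
\begin{equation}\label{eq:dosS}
\int_S\rho_\lambda\le c\int_S(\Lambda^3+\Lambda|\bB|+t)+c\int_\Omega[g-t]_+
\end{equation}
for all compact $S\subset\Omega$, and also to the same bound for all measurable $S\subset\Omega$. Fix a compact $S$. Since $\rho_0\le\rho_\lambda$, we may assume $\lambda>0$.

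Let $\Omega_1\supset S$ be open with compact closure in $\Omega$. Choose smooth $\bF_k\to\bF$ in $W^{1,1}(\Omega_1)\cap L^{3/2}(\Omega_1)$, and let $\bA_k$ be mollifications of $\bA$. Then $\bB_k\to\bB$ in $L^{3/2}_{loc}$, so the defects converge to $g$ in $L^1(\Omega_1)$. The Dirac operators $\D_k$ converge to $\D$ on the common core $C_0^\infty$, hence in the strong resolvent sense.

Take a continuous $f$ with $\one_{[-\lambda,\lambda]}\le f\le\one_{[-2\lambda,2\lambda]}$. Then $f(\D_k)\to f(\D)$ strongly, and Fatou's lemma for Hilbert-Schmidt norms gives
$$
\int_S\rho_\lambda\le\|\one_Sf(\D)\|_{HS}^2\le\liminf_k\|\one_Sf(\D_k)\|_{HS}^2\le\liminf_k\int_S\rho^{(k)}_{2\lambda},
$$
where $\rho^{(k)}$ refers to $\D_k$. Apply Proposition \ref{prop:smooth} in $\Omega_1$ and let $k\to\infty$. Then let $\Omega_1$ exhaust $\Omega$. This gives (\ref{eq:dosS}).
\end{proof}

\subsection{From the density of states to the eigenvalue sum}

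\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S_\tau=\{2V_->\tau\}$. For $u\in C_0^\infty$ the spectral theorem gives $\int_0^\infty\|(1-P_{\sqrt\tau})u\|^2\rd\tau=\|\D u\|^2$. Hence
$$
\int V_-|u|^2=\frac12\int_0^\infty\|\one_{S_\tau}u\|^2\rd\tau\le\int_0^\infty\|\one_{S_\tau}P_{\sqrt\tau}u\|^2\rd\tau+\|\D u\|^2 .
$$
Summing over an orthonormal family in (\ref{eq:var}), we get
\begin{equation}\label{eq:rumin}
\Tr H_-\le\int_0^\infty\Big(\int_{S_\tau}\rho_{\sqrt\tau}\Big)\rd\tau .
\end{equation}
We apply (\ref{eq:dosS}) with $t=g^*(|S_\tau|)$, or with $t=0$ if $|S_\tau|=\infty$. For this choice
$$
\int_{S_\tau}t+\int[g-t]_+=\int_0^{|S_\tau|}g^*,
$$
and the integral of the right side over $\tau$ is $2\int_0^\infty g^*(V_-)^*$. The remaining terms come from integrating
$$
\Lambda^3+\Lambda|\bB|\le4\tau^{3/2}+\tau^{1/2}|\bB|+4(|\bB|+\delta^{-2})\delta^{-1}
$$
over $0<\tau<2V_-(x)$. The bound by $\|g\|_p\|V_-\|_{p'}$ is H\"older's inequality.
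\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lin}]
Take $\Omega=\bR^3$ and $\bF=\bB$. Then (\ref{eq:main}) gives (\ref{eq:lin}). With $\lambda=0$, (\ref{eq:dos}) reads $\int[n/c-t]_+\le\int[|\nabla\bB|-t]_+$. For $p=1$ put $t=0$, and for $p=\infty$ put $t=\|\nabla\bB\|_\infty$. For the other $p$, integrate against $p(p-1)t^{p-2}\rd t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:L}]
Let $r$ be admissible at $x$. Use (\ref{eq:dos}) with $\Omega=D(x,r)$, $\bF=\bB_0$ and $t=r^{-3}$. The right side vanishes, so
$$
\rho_\lambda\le c(\lambda+r^{-1})^3+c(\lambda+r^{-1})|\bB|\qquad\text{a.e.\ in }D(x,r/2).
$$
If $L$ is finite, choose $r=L(x)/2$, so that $L\le5r/2$ on $D(x,r/2)$. Countably many such balls cover $\{L>0\}$. If $L\equiv\infty$, let $r\to\infty$. In both cases the last bound holds a.e.\ with $L$ in place of $r$; on $\{L=0\}$ it is trivial. Now put $\lambda=0$, or use (\ref{eq:rumin}).
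\end{proof}

\section{Geometry of the localization}\label{sec:geo}

Until the end of Section \ref{sec:count} we assume the hypotheses of Proposition \ref{prop:smooth}. By elliptic regularity all $\psi\in\cH_\lambda$ are smooth. We set
$$
\rd\mu=[g-t]_+\rd x,\qquad N=\mu(\bR^3).
$$
The measure $\mu$ is carried by $\Omega$ and has a bounded density.

\subsection{The exceptional points and the averaged field}

Call a ball heavy if its $\mu$-measure exceeds $\e$. The radii of heavy balls are bounded below. We choose heavy balls successively, each disjoint from the previous ones and with radius at most twice the infimum of the radii available. The process stops after at most $N/\e$ steps.

Let $X$ be the set of centers and $d(x)=\dist(x,X)$, with $d=\infty$ if $X$ is empty. A heavy ball $D(x,r)$ meets a chosen ball, and the first such ball has radius at most $2r$. Therefore $d(x)<3r$. We conclude that
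\begin{equation}\label{eq:X}
\#X\le N/\e,\qquad\mu(D(x,r))\le\e\quad\text{if }r\le d(x)/3 .
\end{equation}
Define three lengths on $\bR^3$,
$$
\ell=\min\{\delta/10,\lambda^{-1}\},\qquad a_0=\e\min\{\ell,t^{-1/3}\},\qquad a=\min\{d/3,a_0\}.
$$
Their Lipschitz constants are at most $1/10$, $\e/10$ and $1/3$. We put
$$
\Omega'=\{a>0\}=\Omega\setminus X,\qquad Z=\{x\in\Omega':a(x)<a_0(x)\},\qquad D_x=D(x,a(x)).
$$
Since $ta_0^3\le\e^3$, (\ref{eq:X}) gives
\begin{equation}\label{eq:small}
\mu(D_x)\le\e,\qquad\int_{D_x}g\le2\e\qquad(x\in\Omega').
\end{equation}

We use two standard facts. First, if $\bF_D$ is the mean of $\bF$ over a ball $D$ and $y\in D$, then \cite[Ch.~7]{GT}
\begin{equation}\label{eq:poinc}
\|\bF-\bF_D\|_{L^{3/2}(D)}\le c\int_D|\nabla\bF|,\qquad|\bF(y)-\bF_D|\le c\int_D\frac{|\nabla\bF(y')|}{|y-y'|^2}\rd y' .
\end{equation}
Second, let $h\ge0$ be bounded and $\frac13$-Lipschitz. Then $\frac23h(x)\le h\le\frac43h(x)$ on $D(x,h(x))$. A maximal disjoint family of balls $D(x_i,h(x_i)/10)$ gives a {\it Whitney covering}: the balls $D(x_i,h(x_i)/2)$ cover $\{h>0\}$, and the balls $D(x_i,h(x_i))$ overlap at most $c$ times.

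Let $\oF(x)$ be the mean of $\bF(x+a(x)v)$ over $|v|<1$. Thus $\oF(x)=\bF_{D_x}$ on $\Omega'$. Set
$$
E=\tfrac54|\bF-\oF|+U,\qquad\beta=a^2|\oF| .
$$
By (\ref{eq:g}),
\begin{equation}\label{eq:BF}
|\bB-\oF|\le\tfrac14|\oF|+E\qquad\text{on }\Omega'.
\end{equation}
We regard the field as strong where $\beta>9$ and as weak elsewhere.

\begin{lemma}
For $x\in\Omega'$ (almost every $x$ in the first line),
\begin{gather}
|\nabla\oF(x)|\le ct+ca(x)^{-3}\mu(D_x)\le c\e a(x)^{-3},\label{eq:dF}\\
\sup_{D_x}|\oF-\oF(x)|\le c\e a(x)^{-2},\qquad\|E\|_{L^{3/2}(D_x)}\le c\e^{2/3}.\label{eq:E}
\end{gather}
For every real Lipschitz function $f$ with compact support in $\Omega'$,
\begin{equation}\label{eq:form}
\int Ef^2\le c\e^{2/3}\int\big(|\nabla f|^2+a^{-2}f^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating the definition of $\oF$ bounds $|\nabla\oF(x)|$ by $c$ times the mean of $|\nabla\bF|$ over $D_x$. This gives (\ref{eq:dF}), and hence the first bound in (\ref{eq:E}). The second follows from the first, (\ref{eq:small}) and (\ref{eq:poinc}). For (\ref{eq:form}), apply the H\"older and Sobolev inequalities on each ball of a Whitney covering for $a$ and sum.
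\end{proof}

\subsection{Cells and necks}

A Whitney covering of $Z$ has infinitely many balls, whereas we can afford only $c\,\#X$ exceptional ones. The remaining balls in the weak field region will be grouped into spherical shells. A {\bf cell} is a set
$$
\{y:|y-z|\le400h,\ d(y)\ge h\},\qquad z\in X,\ h>0.
$$
The next lemma is proved in Appendix \ref{app:cover}.

\begin{lemma}\label{lem:cover}
If $X\neq\emptyset$, then $\bR^3\setminus X$ is covered by at most $c\,\#X$ cells and at most $c\,\#X$ pairwise disjoint shells $\{r<|y-z|<R_0\}$. Here $z\in X$, $0\le r<R_0\le\infty$, and $d(y)\ge|y-z|/2$ on the shell.
\end{lemma}

\begin{lemma}[Necks]\label{lem:neck}
There are finitely many pairwise disjoint sets $\cN=\{r<|y-z|<R\}$ with $z\in X$ and $0\le r<R\le a_0(z)$, called {\bf necks}, with the following properties.

(i) Each neck is contained in $Z$, and on it
\begin{equation}\label{eq:neck}
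\tfrac16|y-z|\le a(y)\le\tfrac13|y-z|,\qquad|y-z|^2|\oF(y)|\le\tfrac1{20}.
\end{equation}
In particular $\beta\le1/180$ on the necks.

(ii) Let $\cN^\circ=\{2r<|y-z|<R/2\}$ and
$$
\Theta=\{x\in Z:\beta(x)\le9\}\setminus\bigcup_\cN\cN^\circ,\qquad\Theta^*=\bigcup_{x\in\Theta}D_x .
$$
Then $a^{-3}$ is bounded on $\Theta^*$, and $\int_{\Theta^*}a^{-3}\le c\,\#X$.
\end{lemma}

\begin{proof}
If $X$ is empty, so is $Z$. Otherwise consider a shell from Lemma \ref{lem:cover} that meets $Z$. Its points in $Z$ satisfy $|y-z|\le2d(y)<6a_0(y)$, and hence $|y-z|<7a_0(z)$.

Let $R_1=\min\{R_0,7a_0(z)\}$. For $r<|y-z|\le R_1$ we have $a(y)\ge|y-z|/8$, so $|\nabla\oF|\le c\e|y-z|^{-3}$ by (\ref{eq:dF}). Let $\bF_0$ be the value of $\oF$ at a point of the sphere $|y-z|=R_1$. Integrating radially outwards and then along this sphere gives
\begin{equation}\label{eq:F0}
|\oF(y)-\bF_0|\le c\e|y-z|^{-2}\qquad(r<|y-z|\le R_1).
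\end{equation}
Set $R=\min\{R_0,a_0(z),\frac15|\bF_0|^{-1/2}\}$. If $R>r$, we declare $\{r<|y-z|<R\}$ a neck. On it $d(y)\le a_0(z)<3a_0(y)$. So the neck lies in $Z$, and (i) follows from (\ref{eq:F0}).

Now let $y$ be a point of $\Theta$ in the shell. Then $|y-z|^2|\oF(y)|\le36\beta(y)\le324$, so $|y-z|^2|\bF_0|\le400$ by (\ref{eq:F0}). Together with $|y-z|<R_1$ this gives $|y-z|\le100R$. Therefore
$$
r<|y-z|\le2r\qquad\text{or}\qquad R/2\le|y-z|\le100R .
$$
These points lie in two cells, with $h=r/2$ and $h=R/4$; the first is absent if $r=0$. Hence $\Theta$ is covered by $c\,\#X$ cells. If $x\in Z$ lies in the cell with parameters $z,h$, then $D_x\subset D(z,600h)$ and $a\ge2h/9$ on $D_x$. This proves (ii).
\end{proof}

\subsection{The weights and the local estimate}

On $\Omega'$ define $\omega=\prod_\cN\omega_\cN$, where
$$
\omega_\cN(y)=\frac{R^2}{\max\{|y-z|,r\}^2}\quad\text{if }|y-z|<R,\qquad\omega_\cN(y)=1\quad\text{otherwise}.
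$$
A connected set disjoint from $\cN$ lies in its hole $\{|y-z|\le r\}$ or in its exterior, so $\omega_\cN$ is constant on it. Thus $\omega$ is constant on every connected set that avoids the necks, and it is a constant multiple of $|y-z|^{-2}$ on each neck. Moreover,
\begin{equation}\label{eq:omega}
|\nabla\log\omega|\le2/d\le1/a\quad\text{a.e.},\qquad1\le\omega\le(a_0/a)^2 .
\end{equation}
For the last bound, consider the necks whose balls $D(z,R)$ contain $y$. Of any two, one lies in the hole of the other, because the necks are disjoint and the balls intersect. The product therefore telescopes to at most $(R_{\max}/d(y))^2$, and $R_{\max}\le2a_0(y)$.

Let
$$
s=\min\{a,|\oF|^{-1/2}\}.
$$
Where $s<a$, (\ref{eq:dF}) gives $|\nabla s|\le c\e$. So $s$ is $\frac13$-Lipschitz. We define two functions on $\Omega'$ and a quadratic form:
\begin{gather*}
M=\frac1{\ell s^2}+t\omega,\qquad w(x)=a(x)^{-3}\big(\mu(D_x)+\one_{\Theta^*}(x)\big),\\
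q(\psi)=\|\psi\|^2+\int_{\Omega'}\frac wM|\psi|^2 .
\end{gather*}
The function $M$ will be the main term in the bound on $\rho_\lambda$, and $w$ marks the places where errors occur. The quotient $w/M$ is bounded, since $w$ is bounded and $M\ge\lambda^3$. By (\ref{eq:small}) and (\ref{eq:omega}),
\begin{equation}\label{eq:M}
Ms^3\le1,\qquad ws^3\le2,\qquad M\asymp M(x)\ \text{ on }D(x,s(x)).
\end{equation}
Fubini's theorem, (\ref{eq:X}) and Lemma \ref{lem:neck}(ii) give
\begin{equation}\label{eq:w}
\int_{\Omega'}w\le CN .
\end{equation}

\begin{proposition}[Local estimate]\label{prop:loc}
For all $x\in\Omega'$ and $\psi\in\cH_\lambda$,
\begin{equation}\label{eq:loc}
s(x)^{-3}\int_{D(x,s(x))}|\psi|^2\le CM(x)\,q(\psi).
\end{equation}
\end{proposition}

The counting argument will need the same form $q$ at every point, including the points where $w>0$.

\section{Strong field regime: proof of (\ref{eq:loc}) for $\beta(x)>9$}\label{sec:strong}

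\begin{lemma}[Flux inequality]\label{lem:flux}
Let $O$ be a bounded open set, $\bB_0\in\bR^3$, and $b=|\bB_0|>0$. Suppose that $E\ge0$ and
$$
|\bB-\bB_0|\le\frac b2+E\ \text{ on }O,\qquad\int Ef^2\le\frac1{100}\int\big(|\nabla f|^2+bf^2\big)
$$
for all real Lipschitz $f$ vanishing outside $O$. Then for every Lipschitz spinor $\phi$ vanishing outside $O$, and every $x$,
\begin{equation}\label{eq:flux}
\int_{D(x,b^{-1/2})}|\phi|^2\le cb^{-1/2}\int|\phi||\D\phi|+cb^{-1}\|\D\phi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $e=\bB_0/b$, and let $\bj=\langle\phi,\bsigma\phi\rangle_{\bC^2}$ be the current. Then
\begin{equation}\label{eq:j}
|\bj|=|\phi|^2,\qquad\dv\bj=2\operatorname{Re}\langle\phi,i\D\phi\rangle_{\bC^2},\qquad\|\D\phi\|^2=\|\Pi\phi\|^2+\int\bB\cdot\bj .
\end{equation}
Apply the last identity to $f\xi$, where $f$ is a component of $\phi$ and $\xi$ is a constant unit spinor with $(\bsigma\cdot e)\xi=-\xi$. This gives $\|\Pi f\|^2\ge\int(\bB\cdot e)|f|^2$. Hence
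$$
\|\D\phi\|^2\ge\int\bB\cdot v,\qquad v=|\phi|^2e+\bj .
$$
Write $|v|=\nu|\phi|^2$ with $0\le\nu\le2$. Then $e\cdot v=\frac12\nu^2|\phi|^2$. Since $2(\nu^2-\nu)\ge\nu^2-1$,
$$
\bB\cdot v\ge\Big(\frac b2(\nu^2-\nu)-2E\Big)|\phi|^2\ge\frac b4\big(|\phi|^2+2e\cdot\bj\big)-2E|\phi|^2 .
$$
Let $I=\int E|\phi|^2$. The diamagnetic inequality $|\nabla|\phi||\le|\Pi\phi|$ and (\ref{eq:j}) give
$$
100I\le\|\Pi\phi\|^2+b\|\phi\|^2\le\|\D\phi\|^2+\tfrac52b\|\phi\|^2+I .
$$
Combining the last three displays, we obtain
\begin{equation}\label{eq:pol}
\frac34\|\phi\|^2+2\int e\cdot\bj\le\frac5b\|\D\phi\|^2 .
\end{equation}
Now apply (\ref{eq:pol}) to $h\phi$, where $h(y)=\exp(-\frac15\sqrt b\,|e\cdot(y-x)|)$. Since $\|\D(h\phi)\|^2\le2\|\D\phi\|^2+\frac{2b}{25}\|h\phi\|^2$, we get
$$
\frac7{20}\|h\phi\|^2\le\frac{10}b\|\D\phi\|^2-2\int h^2e\cdot\bj .
$$
The vector field $h^2e$ is the gradient of a function bounded by $\frac52b^{-1/2}$. By (\ref{eq:j}) and an integration by parts, the last term is at most $10b^{-1/2}\int|\phi||\D\phi|$. Finally, $h\ge\exp(-1/5)$ on $D(x,b^{-1/2})$.
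\end{proof}

Fix $x$ with $\beta(x)>9$. Put $\bB_0=\oF(x)$, $b=|\bB_0|$ and $s_0=s(x)=b^{-1/2}<a(x)/3$. With $\theta(u)=\min\{1,[2-u]_+\}$, define
$$
\chi_0(y)=\theta\Big(\frac{10|\oF(y)-\bB_0|}b\Big)\,\Big[1-\theta\Big(\frac{a(y)}{s_0}\Big)\Big]\,\theta\Big(\frac{|y-x|}{\ell(x)}\Big).
$$
By (\ref{eq:E}), $\chi_0=1$ on $D(x,s_0)$. Let $O$ be the component of $\{\chi_0>0\}$ containing $x$. Then $\chi=\chi_0\one_O$ is Lipschitz with compact support in $\Omega'$. On $O$ we have
\begin{equation}\label{eq:O}
|\oF-\bB_0|<b/5,\qquad a>s_0,\qquad\ell\ge\tfrac45\ell(x).
\end{equation}
These bounds have three consequences.

First, (\ref{eq:BF}) gives $|\bB-\bB_0|\le b/2+E$ on $O$. Together with (\ref{eq:form}) this verifies the hypotheses of Lemma \ref{lem:flux}.

Second, $\beta>4/5$ on $O$. So $O$ meets no neck, and $\omega$ is constant on $O$. Also $s^2\ge\frac56s_0^2$ on $O$. Hence
\begin{equation}\label{eq:MO}
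M\le cM(x)\qquad\text{on }O.
\end{equation}

Third, let $y\in O$ and $a(y)<2s_0$. Then $a_0(y)\ge\frac45a_0(x)>2s_0$, so $y\in Z$. Moreover $\beta(y)<24/5$. Thus $y\in\Theta$, and $s_0^{-3}\le8w(y)$. With (\ref{eq:dF}) we conclude that, a.e.\ on $O$,
\begin{equation}\label{eq:chi}
b|\nabla\chi|\le c|\nabla\oF|+s_0^{-3}\one_{\{a<2s_0\}}+\frac b{\ell(x)}\le c\big(M(x)+w\big).
\end{equation}
The first inequality also shows that $|\nabla\chi|\le c/s_0$.

Apply (\ref{eq:flux}) to $\phi=\chi\psi$. We have $|\D\phi|\le|\D\psi|+|\nabla\chi||\psi|$, $\|\D\psi\|\le\lambda\|\psi\|$ and $\lambda\le1/\ell(x)\le1/s_0$. Therefore
$$
s_0^{-3}\int_{D(x,s_0)}|\psi|^2\le cb\lambda\|\psi\|^2+c\int_Ob|\nabla\chi||\psi|^2\le cM(x)\|\psi\|^2+c\int_Ow|\psi|^2 .
$$
By (\ref{eq:MO}) this is at most $cM(x)q(\psi)$. \qed

\section{Weak field regime: proof of (\ref{eq:loc}) for $\beta(x)\le9$}\label{sec:weak}

\begin{lemma}[Hardy-Dirac inequality]\label{lem:hardy}
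For every Lipschitz spinor $\phi$ with compact support in $\bR^3\setminus\{0\}$,
$$
\int|y||\D\phi|^2\ge\frac18\int\Big(|y|\,|\nabla|\phi||^2+\frac{|\phi|^2}{|y|}\Big)-\int|y||\bB||\phi|^2 .
$$
\end{lemma}

\begin{proof}
We may assume that $\phi$ is smooth. With $\hat y=y/|y|$, an integration by parts gives
$$
\int|y||\D\phi|^2=\int|y|\big(|\Pi\phi|^2+\bB\cdot\bj\big)+\int\langle\phi,\bsigma\cdot(\hat y\times\Pi)\phi\rangle_{\bC^2}.
$$
Split $\Pi\phi$ into its radial part $\Pi_r\phi$ and its tangential part $\Pi_\perp\phi$, which has two components. The last integrand is bounded in modulus by
$$
\sqrt2\,|\phi||\Pi_\perp\phi|\le\frac34|y||\Pi_\perp\phi|^2+\frac23\frac{|\phi|^2}{|y|}.
$$
Since $\dv\hat y=2/|y|$, we have $\int|\phi|^2/|y|=-\int|\phi|\,\partial_r|\phi|$. The Schwarz and diamagnetic inequalities then give $\int|\phi|^2/|y|\le\int|y||\Pi_r\phi|^2$. Hence
$$
\int|y||\D\phi|^2\ge\frac14\int|y||\Pi\phi|^2-\int|y||\bB||\phi|^2 .
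$$
Use the diamagnetic inequality on one half of the first term and the Hardy inequality just proved on the other half.
\end{proof}

Let $\beta(x)\le9$, so that $s(x)\ge a(x)/3$. There are three cases.

\medskip
{\it Case 1: $x\notin Z$.} Then $a(x)=a_0(x)$, so $s(x)^{-3}\le C(\ell(x)^{-3}+t)\le CM(x)$. This gives (\ref{eq:loc}).

\medskip
{\it Case 2: $x\in\Theta$.} On $D(x,s(x))$ we have $w\ge a^{-3}\ge(4s(x))^{-3}$ and $M\le cM(x)$. Again (\ref{eq:loc}) follows.

\medskip
{\it Case 3: $x\in\cN^\circ$ for a neck $\cN$.} Take its center $z$ as the origin. By (\ref{eq:BF}) and (\ref{eq:neck}), $|\bB|\le\frac1{16}|y|^{-2}+E$ on $\cN$. Let $\phi$ be a Lipschitz spinor vanishing outside $\cN$ and near the origin. Lemma \ref{lem:hardy}, together with (\ref{eq:form}) for $f=|y|^{1/2}|\phi|$, gives
$$
\int\frac{|\phi|^2}{|y|}\le32\int|y||\D\phi|^2
$$
if $\e$ is small.

Take $\phi=\eta\psi$, where $0\le\eta\le1$, $\eta=1$ on $\cN^\circ$, $\eta=0$ outside $\cN$, and $|\nabla\eta|\le c/|y|$. If $r=0$, we also cut off at a radius $r'$ and let $r'\to0$; the error is $O(r'^2)$ because $\psi$ is locally bounded. We obtain
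\begin{equation}\label{eq:ends}
\int_\cN\frac{|\psi|^2}{|y|}\le cR\lambda^2\|\psi\|^2+c\int_{\cN\setminus\cN^\circ}\frac{|\psi|^2}{|y|}.
\end{equation}

On $\cN$ we have $s=a\asymp|y|$ and $\ell\asymp\ell(z)$, and $\omega$ is a constant multiple of $|y|^{-2}$. So there is a number $m\ge1/\ell(z)\ge R\lambda^2$ such that
$$
M\asymp m|y|^{-2},\qquad\frac{a^{-3}}M\asymp\frac1{m|y|}\qquad\text{on }\cN .
$$
Since $\cN\setminus\cN^\circ\subset\Theta$, we have $w\ge a^{-3}$ on this set. Dividing (\ref{eq:ends}) by $m$ therefore yields
$$
\int_\cN\frac{a^{-3}}M|\psi|^2\le c\,q(\psi).
$$
As $D(x,s(x))\subset\cN$, this implies (\ref{eq:loc}). The proof of Proposition \ref{prop:loc} is complete. \qed

\section{Counting the states: proof of Proposition \ref{prop:smooth}}\label{sec:count}

\subsection{A pointwise bound}

The following elliptic estimate is proved in Appendix \ref{app:ell}.

\begin{lemma}\label{lem:ell}
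There is a universal $\e_1>0$ with the following property. Let $D=D(x_0,r)$ and $u=[|\bB|-2r^{-2}]_+\one_D$, and suppose $\|u\|_{3/2}\le\e_1$. Then there is a function $k\ge0$ with $\int_Dk^2\le cr^2\|u\|_{6/5}^2$ such that
$$
|\psi(x)|^2\le c\big(1+k(x)^2\big)r^{-3}\int_D\big(|\psi|^2+r^2|\D\psi|^2+r^4|\D^2\psi|^2\big)
$$
for every smooth spinor $\psi$ and every $x\in D(x_0,r/2)$.
\end{lemma}

Take a Whitney covering for $s$, with balls $D_i=D(x_i,s_i)$ and $s_i=s(x_i)$. Let $u_i$ be the function $u$ for $D_i$. By (\ref{eq:BF}) and (\ref{eq:E}), $u_i\le E$. So $\|u_i\|_{3/2}\le\e_1$ if $\e$ is small.

By (\ref{eq:small}) and the first bound in (\ref{eq:poinc}) on $D_{x_i}$, we have $|\bF_{D_i}|\le(1+c\e)s_i^{-2}$. Now use $|\bB|\le\frac54|\bF|+U$, the second bound in (\ref{eq:poinc}) on $D_i$, and $ts_i^3\le\e^3$. This gives
$$
u_i(y)\le c\int_{D_i}\frac{\rd\mu(y')}{|y-y'|^2}+[g(y)-t]_+^{2/3}\qquad(y\in D_i).
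$$
The inequalities of Minkowski and H\"older yield $\|u_i\|_{6/5}\le cs_i^{1/2}(\mu(D_i)+\mu(D_i)^{2/3})$. Since $\mu(D_i)\le1$, the functions $k_i$ from Lemma \ref{lem:ell} satisfy $\int_{D_i}k_i^2\le cs_i^3\mu(D_i)$. Consequently
\begin{equation}\label{eq:kappa}
\kappa=\sum_is_i^{-3}k_i^2\one_{D_i}\qquad\text{satisfies}\qquad\int\kappa\le cN .
\end{equation}
For $\psi\in\cH_\lambda$ we have
$$
s_i^{-3}\big(s_i^2\|\D\psi\|^2+s_i^4\|\D^2\psi\|^2\big)\le2\lambda s_i^{-2}\|\psi\|^2\le2M(x_i)\|\psi\|^2.
$$
So Lemma \ref{lem:ell}, Proposition \ref{prop:loc} and (\ref{eq:M}) give
\begin{equation}\label{eq:point}
|\psi(x)|^2\le CM(x)\big(1+s(x)^3\kappa(x)\big)q(\psi)\qquad(x\in\Omega',\ \psi\in\cH_\lambda).
\end{equation}

\subsection{The trace argument}

For a bounded operator $K\ge0$ on $\cH_\lambda$ let $\rho[K]=\sum_j|K^{1/2}v_j|^2$, where $\{v_j\}$ is an orthonormal basis of $\cH_\lambda$. For bounded $h\ge0$ we have
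$$
\int h\rho[K]=\Tr K^{1/2}hK^{1/2}=\Tr h^{1/2}Kh^{1/2},
$$
with $K$ extended by zero. Hence $\rho[K]$ is additive in $K$.

Let $G$ be the compression of $\one_{\Omega'}w/M$ to $\cH_\lambda$, and let $T=(1+G)^{-1}$. Then $q(T^{1/2}v)=\|v\|^2$. Thus (\ref{eq:point}) bounds the norms of the two linear functionals $v\mapsto(T^{1/2}v)_\alpha(x)$, $\alpha=1,2$. The sum of their squared norms is $\rho[T](x)$, so
$$
\rho[T]\le CM(1+s^3\kappa)\qquad\text{on }\Omega'.
$$
Since $1-T=T^{1/2}GT^{1/2}$, we conclude from (\ref{eq:M}), (\ref{eq:w}) and (\ref{eq:kappa}) that
$$
\int\rho[1-T]=\Tr T^{1/2}GT^{1/2}=\int_{\Omega'}\frac wM\rho[T]\le C\int_{\Omega'}(w+\kappa)\le CN .
$$
Finally, $\rho_\lambda=\rho[T]+\rho[1-T]$ and $Ms^3\le1$. Therefore
\begin{equation}\label{eq:rhoM}
\int_{\Omega'}[\rho_\lambda-CM]_+\le CN .
\end{equation}

\subsection{Estimate of $M$}

By (\ref{eq:omega}) and (\ref{eq:BF}),
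$$
M\le\frac{|\oF|}\ell+\frac1{a^2}\Big(\frac1\ell+ta_0^2\Big)\le c\Big(\frac{|\bB|}\ell+\frac U\ell+\frac{|\bF-\oF|}a+\frac1{a^2a_0}\Big).
$$
We show that each of the last three terms is at most $C(\ell^{-3}+t)$ plus a nonnegative function of integral at most $CN$.

For the first, $U/\ell\le\ell^{-3}+U^{3/2}\le\ell^{-3}+t+[g-t]_+$. For the second, (\ref{eq:poinc}) gives
$$
\frac{|\bF(x)-\oF(x)|}{a(x)}\le ct+\frac c{a(x)}\int_{D_x}\frac{\rd\mu(y)}{|x-y|^2},
$$
and the last term has integral at most $cN$ by Fubini's theorem. The third equals $a_0^{-3}\le C(\ell^{-3}+t)$ outside $Z$. If $x\in Z$ and $z\in X$ is a nearest point, then $|x-z|=3a(x)<3a_0(x)$ and $a_0(x)\asymp a_0(z)$. Hence
$$
\int_Z\frac1{a^2a_0}\le c\sum_{z\in X\cap\Omega}\frac1{a_0(z)}\int_{D(z,ca_0(z))}\frac{\rd x}{|x-z|^2}\le c\,\#X\le CN .
$$
Since $\ell^{-1}\le10\Lambda$ and $\e$ is universal, (\ref{eq:rhoM}) now implies (\ref{eq:dos}). This proves Proposition \ref{prop:smooth}, and with it Theorems \ref{thm:main} and \ref{thm:dos}. \qed

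\section{Examples: proof of Proposition \ref{prop:opt}}\label{sec:ex}

Use cylindrical coordinates $(r,\vartheta,x_3)$. Let $h$ be smooth, with $h=0$ near $0$ and $h=1$ on $[1,\infty)$. Set
$$
\bA^b=\tfrac12h(r)\nabla\vartheta-\tfrac b2r^2e_3,\qquad\bB^b=\nabla\times\bA^b=\Big(-bx_2,\,bx_1,\,\frac{h'(r)}{2r}\Big).
$$

\begin{lemma}\label{lem:quasi}
For large $b$ there is a subspace of $C_0^\infty(D(0,4);\bC^2)$ of dimension at least $b/48$ on which the Dirac operator of $\bA^b$ satisfies $\|\D\psi\|\le e^{-b/100}\|\psi\|$.
\end{lemma}

\begin{proof}
Let $u=u(r,x_3)$ be supported in $r>1$. A direct computation gives
$$
\D\Big[r^{-1/2}u\binom{e^{-i\vartheta}}{-i}\Big]=-r^{-1/2}(Qu)\binom{e^{-i\vartheta}}{i},\qquad Q=\partial_r+i\partial_3+\tfrac b2r^2 .
$$
So it suffices to bound $\|Qu\|/\|u\|$ in $L^2(\rd r\rd x_3)$. Put $\zeta=r-2+ix_3$ and
$$
u_0=\exp\Big(b\big(\tfrac43+2\zeta+\tfrac12\zeta^2-\tfrac16r^3\big)\Big).
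$$
Then $Q(fu_0)=0$ for every polynomial $f(\zeta)$. We have $|u_0|=\exp(-\frac b2|\zeta|^2-\frac b6(r-2)^3)$, which lies between $e^{-2b|\zeta|^2/3}$ and $e^{-b|\zeta|^2/3}$ for $|\zeta|\le1$.

Let $u=\eta fu_0$, where $\eta\in C_0^\infty(\{|\zeta|<1\})$ equals $1$ for $|\zeta|\le1/2$, and $\deg f\le b/48$. Then
$$
\|Qu\|\le ce^{-b/12}\|f\|_{L^2(|\zeta|<1)},\qquad\|u\|\ge e^{-b/24}\|f\|_{L^2(|\zeta|<1/4)}.
$$
By the orthogonality of the monomials, the ratio of these two norms of $f$ is at most $4^{1+b/48}$. The lemma follows since $\frac1{24}-\frac{\log4}{48}>\frac1{100}$.
\end{proof}

Let $\widetilde\bA^b$ be $\bA^b$ multiplied by a fixed cutoff in $C_0^\infty(D(0,5))$ that equals $1$ on $D(0,4)$. For $b\ge1$ its field has $C^1$ norm at most $cb$.

\medskip
{\it Proof of (i).} Take $\widetilde\bA^b$ and $V=-\tau\one_{D(0,4)}$ with $0<\tau<1$. If $b$ is large depending on $\tau$, Lemma \ref{lem:quasi} gives $\Tr H_-\ge b\tau/100$. The first two terms in (\ref{eq:lin}) are at most $cb\tau^{3/2}$, and $\|\nabla\bB\|_p\|V_-\|_{p'}\le cb\tau$. Let $\tau\to0$.

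\medskip
{\it Proof of (ii).} For all large $k$ choose disjoint cubes of side $k^{-2}$ inside a fixed ball, and let $V$ be minus the indicator function of this ball. The $k$-th cube contains at least $c^{-1}k^{-6}2^{3k}$ disjoint balls $D(y,5\cdot2^{-k})$. On each of them put
$$
\bA(x)=b_k^{-1}2^k\widetilde\bA^{100k}\big(2^k(x-y)\big),\qquad b_k=100k\,2^{(2+\alpha)k},
$$
and put $\bA=0$ elsewhere. The fields of the pieces have disjoint supports and uniformly bounded $C^\alpha$ norms, so $\bB\in C^\alpha$. For the vector potential $b_k\bA$, each ball in the $k$-th cube supports a nonzero spinor with $\|\D\psi\|\le2^ke^{-k}\|\psi\|\le\frac12\|\psi\|$. Hence $\Tr H(b_k)_-\ge c^{-1}k^{-6}2^{3k}$, which proves (ii).

\medskip
{\it Proof of (iii).} Cut off the first component of $\bB^b$ in the variable $x_2$, and the second in $x_1$. This gives a smooth field $(B_1,B_2,B_3)$ that is bounded by $cb$, agrees with $\bB^b$ on $D(0,4)$, and has $\partial_jB_j=0$ for each $j$. Let $h_0,h_1$ be smooth $1$-periodic functions with mean $1$ and disjoint supports. Define
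$$
\bB_m=\big(B_1h_0(mx_2)h_1(mx_3),\ B_2h_0(mx_3)h_1(mx_1),\ B_3h_0(mx_1)h_1(mx_2)\big).
$$
This field is divergence free and bounded by $cb$. Its components have disjoint supports, so its direction is locally constant wherever it is defined.

Consider the Poincar\'e gauges $\int_0^1u\,\bB_m(ux)\times x\rd u$. They are bounded on $D(0,4)$ uniformly in $m$. Expand $h_0,h_1$ in Fourier series and use the Riemann-Lebesgue lemma. As $m\to\infty$, these gauges converge to the Poincar\'e gauge of $\bB^b$ at every $x\in D(0,4)$ with rationally independent coordinates. Hence they converge in $L^2(D(0,4))$.

With $V$ and $b$ as in (i), Lemma \ref{lem:quasi} and a gauge transformation show that the corresponding operators satisfy $\liminf_m\Tr(H_m)_-\ge b\tau/100$. The proposed upper bound is at most $cb\tau^{3/2}$. This is a contradiction for small $\tau$. \qed

\appendix
\section{Proof of the technical lemmas}

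\subsection{Proof of the covering Lemma \ref{lem:cover}}\label{app:cover}

Define sets $X_k$, $k\in{\bf Z}$, as follows. Put $X_k=X$ if the mutual distances in $X$ are at least $2^k$. For larger $k$, let $X_k$ be a maximal subset of $X_{k-1}$ with mutual distances at least $2^k$. Every point of $X$ lies within $2^{k+1}$ of $X_k$. For $z\in X_k$ let
$$
S(z,k)=\{2^{k+3}\le|y-z|\le2^{k+5}\},\qquad S'(z,k)=S(z,k)\cap\{d\ge2^{k+3}\}.
$$
If $2^{k+3}\le d(y)<2^{k+4}$, then $y\in S'(z,k)$ for some $z\in X_k$. So the sets $S'(z,k)$ cover $\bR^3\setminus X$. Each of them is contained in a cell.

Call $(z,k)$ crowded if another point of $X_k$ is at distance less than $2^{k+7}$ from $z$, and isolated otherwise. In the first case one of the two points lies in $X_k\setminus X_{k+7}$. Any point is within $2^{k+7}$ of at most $c$ points of $X_k$. So the number of crowded pairs is at most
$$
c\sum_k\#(X_k\setminus X_{k+7})\le7c\,\#X .
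$$
If $(z,k)$ is isolated, every point of $X$ has distance at most $2^{k+1}$ or at least $2^{k+6}$ from $z$. Hence $d(y)\ge|y-z|/2$ on $S(z,k)$.

For each $z$, split the set of $k$ with $z\in X_k$ and $(z,k)$ isolated into maximal intervals of integers. There are at most $c\,\#X$ intervals in all. To an interval with endpoints $k_1\le k_2$, possibly infinite, we assign the shell
$$
\{2^{k_1+3}<|y-z|<2^{k_2+5}\}.
$$
It is contained in the union of the corresponding sets $S(z,k)$, and it contains $S'(z,k)$ for $k_1<k<k_2$. The crowded pairs and the finite endpoints give $c\,\#X$ cells, which cover the rest.

Shells with the same center are disjoint, because distinct intervals are separated by at least one integer. Suppose that $y\in S(z,k)\cap S(z',k')$ for isolated pairs with $z\neq z'$ and $k\le k'$. Then $|y-z'|\le2d(y)\le2|y-z|$, so $|z-z'|<2^{k+7}$. Since $z'\in X_k$, the pair $(z,k)$ would be crowded. Thus all the shells are disjoint. \qed

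\subsection{Proof of the elliptic Lemma \ref{lem:ell}}\label{app:ell}

By scaling let $r=1$. Let $J^2$ be the integral on the right side of the claim. Choose $\eta,\eta_1\in C_0^\infty(D)$ with values in $[0,1]$, such that $\eta=1$ on $D(x_0,1/2)$ and $\eta_1=1$ on the support of $\eta$. The Sobolev and diamagnetic inequalities and (\ref{eq:j}) give
$$
\|\eta_1\psi\|_6^2\le c\|\Pi\eta_1\psi\|^2\le cJ^2+c\e_1\|\eta_1\psi\|_6^2 .
$$
Hence $\|\eta_1\psi\|_6\le cJ$ if $\e_1$ is small.

Kato's inequality gives $-\Delta|\psi|\le|\Pi^2\psi|\le|\D^2\psi|+|\bB||\psi|$ in the sense of distributions. So $f=\eta|\psi|$ satisfies
$$
-\Delta f\le uf+\big(2f+\eta|\D^2\psi|+|\psi|\Delta\eta\big)-2\dv\big(|\psi|\nabla\eta\big).
$$
Convolve with $(4\pi|x|)^{-1}$. This kernel is in $L^2_{loc}$ and its gradient is in $L^{6/5}_{loc}$. We obtain
$$
f\le cJ+Kf\quad\text{on }D,\qquad Kf:=(-\Delta)^{-1}(uf).
$$
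The operator $K$ preserves positivity. By the Hardy-Littlewood-Sobolev inequality, its norm on $L^6(D)$ is at most $c\e_1\le1/2$, and $\|K1\|_6\le c\|u\|_{6/5}$. Therefore $k=\sum_{j\ge1}K^j1$ satisfies $\|k\|_{L^6(D)}\le c\|u\|_{6/5}$. This function does not depend on $\psi$.

Iterating the inequality for $f$ gives $f\le cJ(1+k)+\|f\|_\infty K^j1$ for every $j$. The last term tends to zero wherever $k$ is finite. Hence $f\le cJ(1+k)$ on $D$. \qed

\begin{thebibliography}{BFFGS}

\bibitem[BF]{BF} G. A. Bley and S. Fournais: {\sl Hardy-Lieb-Thirring inequalities for fractional Pauli operators}, arXiv:1801.06398.

\bibitem[BFFGS]{BFFGS} L. Bugliaro, C. Fefferman, J. Fr\"ohlich, G. M. Graf and J. Stubbe: {\sl A Lieb-Thirring bound for a magnetic Pauli Hamiltonian}, Commun. Math. Phys. {\bf 187}, 567--582 (1997).

\bibitem[BFG]{BFG} L. Bugliaro, C. Fefferman and G. M. Graf: {\sl A Lieb-Thirring bound for a magnetic Pauli Hamiltonian, II}, Rev. Mat. Iberoamericana {\bf 15}, 593--619 (1999).

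\bibitem[CK]{CK} P. B. Callahan and S. R. Kosaraju: {\sl A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields}, J. ACM {\bf 42}, 67--90 (1995).

\bibitem[DELV]{DELV} J. Dolbeault, M. J. Esteban, M. Loss and L. Vega: {\sl An analytical proof of Hardy-like inequalities related to the Dirac operator}, J. Funct. Anal. {\bf 216}, 1--21 (2004).

\bibitem[E95]{E95} L. Erd\H os: {\sl Magnetic Lieb-Thirring inequalities}, Commun. Math. Phys. {\bf 170}, 629--668 (1995).

\bibitem[E05]{E05} L. Erd\H os: {\sl Recent developments in quantum mechanics with magnetic fields}, arXiv:math-ph/0510055.

\bibitem[ES99]{ES99} L. Erd\H os and J. P. Solovej: {\sl Semiclassical eigenvalue estimates for the Pauli operator with strong non-homogeneous magnetic fields, I}, Duke Math. J. {\bf 96}, 127--173 (1999).

\bibitem[ES01]{ES01} L. Erd\H os and J. P. Solovej: {\sl The kernel of Dirac operators on $S^3$ and $\bR^3$}, Rev. Math. Phys. {\bf 13}, 1247--1280 (2001).

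\bibitem[ES04a]{ES04a} L. Erd\H os and J. P. Solovej: {\sl Uniform Lieb-Thirring inequality for the three-dimensional Pauli operator with a strong non-homogeneous magnetic field}, Ann. Henri Poincar\'e {\bf 5}, 671--741 (2004); arXiv:math-ph/0304017.

\bibitem[ES04b]{ES04b} L. Erd\H os and J. P. Solovej: {\sl Magnetic Lieb-Thirring inequalities with optimal dependence on the field strength}, J. Stat. Phys. {\bf 116}, 475--506 (2004); arXiv:math-ph/0306066.

\bibitem[FK]{FK} R. L. Frank and H. Kova\v r\'\i k: {\sl Lieb-Thirring inequality for the 2D Pauli operator}, arXiv:2404.09926.

\bibitem[FL]{FL} R. L. Frank and M. Loss: {\sl Which magnetic fields support a zero mode?}, J. Reine Angew. Math. {\bf 788} (2022); arXiv:2012.13646.

\bibitem[FGW]{FGW} J. Fr\"ohlich, G. M. Graf and J. Walcher: {\sl On the extended nature of edge states of quantum Hall Hamiltonians}, Ann. Henri Poincar\'e {\bf 1}, 405--442 (2000).

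\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger: {\sl Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem[Gr]{Gr} A. Grothendieck: {\sl Sur certains sous-espaces vectoriels de $L^p$}, Canad. J. Math. {\bf 6}, 158--160 (1954).

\bibitem[Li]{Li} P. Li: {\sl On the Sobolev constant and the $p$-spectrum of a compact Riemannian manifold}, Ann. Sci. \'Ecole Norm. Sup. {\bf 13}, 451--468 (1980).

\bibitem[LLS]{LLS} E. H. Lieb, M. Loss and J. P. Solovej: {\sl Stability of matter in magnetic fields}, Phys. Rev. Lett. {\bf 75}, 985--989 (1995).

\bibitem[LSY]{LSY} E. H. Lieb, J. P. Solovej and J. Yngvason: {\sl Asymptotics of heavy atoms in high magnetic fields: II. Semiclassical regions}, Commun. Math. Phys. {\bf 161}, 77--124 (1994).

\bibitem[LY]{LY} M. Loss and H.-T. Yau: {\sl Stability of Coulomb systems with magnetic fields: III. Zero energy bound states of the Pauli operator}, Commun. Math. Phys. {\bf 104}, 283--290 (1986).

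\bibitem[NN]{NN} H. B. Nielsen and M. Ninomiya: {\sl The Adler-Bell-Jackiw anomaly and Weyl fermions in a crystal}, Phys. Lett. B {\bf 130}, 389--396 (1983).

\bibitem[Ro]{Ro} G. V. Rozenblum: {\sl Distribution of the discrete spectrum of singular differential operators}, Dokl. Akad. Nauk SSSR {\bf 202}, 1012--1015 (1972).

\bibitem[Ru]{Ru} M. Rumin: {\sl Balanced distribution-energy inequalities and related entropy bounds}, Duke Math. J. {\bf 160}, 567--597 (2011).

\bibitem[Sh]{Sh} Z. Shen: {\sl On the moments of negative eigenvalues for the Pauli operator}, J. Diff. Eq. {\bf 149}, 292--327 (1998) and {\bf 151}, 420--455 (1999).

\bibitem[Sob]{Sob} A. Sobolev: {\sl Lieb-Thirring inequalities for the Pauli operator in three dimensions}, IMA Vol. Math. Appl. {\bf 95}, 155--188 (1997).

\bibitem[Ts]{Ts} C.-J. Tsai: {\sl Dirac spectral flow on contact three manifolds I: eigensection estimates and spectral asymmetry}, arXiv:1307.4604.

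\end{thebibliography}
\end{document}
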